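\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\B}{\mathbf B}\newcommand{\V}{\mathbf V}\newcommand{\U}{\mathbf U}
\newcommand{\x}{\mathbf x}\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\dd}{\mathfrak d}
\newcommand{\cC}{\mathcal C}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}\newcommand{\cY}{\mathcal Y}\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\tp}{top}\DeclareMathOperator{\bt}{bot}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Frac}{Frac}\DeclareMathOperator{\Cl}{Cl}

\begin{document}
\title{GENERALIZED CLUSTER STRUCTURES FROM $R$-MATRICES AND REAL SIMPLE MODULES}
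\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $R$-matrices produce generalized cluster algebras. Consider a monoidal category with $R$-matrices whose Grothendieck ring is factorial and whose central objects have duals. Suppose that it contains one sufficiently large commuting family of real simple objects. We prove that this family can be mutated uniquely in every direction, and that the exchange relations necessarily have the form introduced by Chekhov and Shapiro. The Grothendieck ring is then the upper generalized cluster algebra. No exchange matrix or exchange relation is assumed, and the degrees are arbitrary. Moreover, every real simple object is a cluster monomial of one of the resulting seeds. As an application, we study quantum loop algebras at roots of unity. In type $A$ the real simple modules are exactly the generalized cluster monomials, and more than one mutation class may be needed. In types $D$ and $E$ there is no generalized cluster structure over the Frobenius subring.
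\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Generalized cluster algebras \cite{CS} have exchange polynomials of arbitrary degree in place of binomials. Categorical models for them have been sought in two directions. On the additive side, Lin \cite{Lin} extended the theory of Derksen, Weyman and Zelevinsky \cite{DWZ} to quivers with nilpotent loops. This interprets $\mathbf g$-vectors and $F$-polynomials for degrees at most $2$, under a local freeness hypothesis. On the monoidal side, in the sense of Hernandez and Leclerc \cite{HL}, Gleitz \cite{Gl} found generalized cluster algebras in the Grothendieck rings of quantum loop algebras at roots of unity, for $\mathfrak{sl}_2$ and in one case for $\mathfrak{sl}_3$. Fraser \cite{Fr} conjectured an extension to $\mathfrak{sl}_N$, and An, Li and Luo \cite{ALL} proved the ring isomorphism for $\mathfrak{sl}_3$. In all this work the generalized cluster structure is written down first, and a category is then matched to it.

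In this paper, we start from the category and derive the structure. Let $R$ be a factorial Grothendieck ring and $\B$ its basis of simple classes. A class $M\in\B$ is \textbf{real} if $M^2\in\B$. We assume that $\B$ carries an \textbf{$R$-matrix degree} (Definition \ref{def:Lambda}), which records the basic properties of renormalized $R$-matrices. We also assume that there is a \textbf{centre} $\V\subset\B$ (Definition \ref{def:centre}), whose elements commute with everything and have duals. They need not be real; Frobenius pull-backs are the model. Let $Z$ be the span of $\V$, and let $\U\subset\V$ be the group of invertible classes.

A \textbf{cluster} is a commuting family $\x=(x_1,\dots,x_n)$ of non-associate real primes such that every simple class commuting with $\x$ is $Vx^a$ for some $V\in\V$ and $a\in\N^n$. The definition involves no quiver and no exchange relation.

\begin{thm}[Theorem \ref{thm:exchange}, Proposition \ref{pro:shape}, Theorem \ref{thm:mutation}]\label{A}
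Let $\x$ be a cluster.
\begin{enumerate}
\item For each $k$ there is, up to $\U$, exactly one $x_k'$ not associate to $x_k$ which forms a cluster with the $x_i$, $i\ne k$.
\item There are a skew-symmetrizable matrix $B=(b_{ik})$, integers $d_k\ge1$ and nonnegative combinations $z_{k,s}$ of elements of $\V$, with $z_{k,0},z_{k,d_k}\in\U$, such that
\[x_kx_k'=\sum_{s=0}^{d_k}z_{k,s}\prod_i x_i^{\,s[b_{ik}]_++(d_k-s)[-b_{ik}]_+}.\]
\item These data form a generalized seed. Every seed obtained from it by mutations consists of a cluster and its exchange relations. Thus all cluster monomials are real simple classes. The ring $R$ is the upper generalized cluster algebra of the seed.
\end{enumerate}
\end{thm}

There is a converse to the last statement about cluster monomials.

\begin{thm}[Theorem \ref{thm:completion}]\label{B}
Suppose that one cluster exists. Then the clusters are exactly the maximal commuting families of non-associate real primes, and they all have the same size. Every real simple class is, up to $\U$, a cluster monomial of one of the seeds in Theorem \ref{A}.
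\end{thm}

We apply these results to the category $\cC$ studied by Gleitz and Fraser. It consists of modules over the restricted quantum loop algebra of a simply-laced $\mathfrak g$ at $\varepsilon$, where $\varepsilon^2$ has order $\ell\ge2$. Let $Z_G\subset K_0(\cC)$ be the subring spanned by the Frobenius pull-backs.

\begin{thm}[Theorem \ref{thm:A}, Example \ref{ex}, Theorem \ref{thm:DE}]\label{C}
\leavevmode
\begin{enumerate}
\item Let $\mathfrak g=\mathfrak{sl}_N$. A simple module in $\cC$ is real if and only if its class is a cluster monomial of a generalized seed over $Z_G$ arising from Theorem \ref{A}. Each such seed has upper algebra $K_0(\cC)$. For $N=4$ and $\ell=2$, no single mutation class accounts for all real simple modules.
\item Let $\mathfrak g$ be of type $D$ or $E$. Then $K_0(\cC)$ is not an upper generalized cluster algebra over $Z_G$. In fact it lies in no Laurent polynomial ring $Z_G[x_1^{\pm1},\dots,x_n^{\pm1}]$ with $x_i\in K_0(\cC)$.
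\end{enumerate}
\end{thm}

Part (1) contains the existence assertion in the conjectures of Gleitz and Fraser. We do not compare our seeds with the explicit quivers that they propose. Our concern is the converse inclusion and the dependence on the type.

The closest earlier result to Theorem \ref{A} is the theorem of Kang, Kashiwara, Kim and Oh \cite{KKKO18}, with its version for quantum affine algebras \cite{KKOP}. It takes as input an exchange matrix and simple modules for all first mutations, and its exchange relations are binomial. Qin \cite{Qin} also starts from a given cluster structure. Our clusters adapt the Laurent families of \cite{KK,KKOP24}, and our axioms for $R$-matrices come from \cite{KKKO15,KKKO18}. For symmetric quiver Hecke algebras, Sakamoto \cite{Sa} has recently developed a monoidal analogue of cluster-tilting theory. He identifies Laurent families with maximal commuting families of real primes, and Theorem \ref{B} extends this to our setting. The new points in Theorem \ref{A} are that no cluster structure is presupposed, and that exchange relations of higher degree appear and are the only possibility.

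Two limits should be stated. The existence of one cluster is a hypothesis. Also, we do not prove that all clusters are connected by mutations. For quiver Hecke algebras that is the reachability conjecture, proved in acyclic type in \cite{Sa}. At roots of unity it is false, by Theorem \ref{C}(1).

The paper is organized as follows. In Section \ref{s2}, we set up the axioms and study localization at a real element. In Section \ref{s3}, we construct the exchange polynomials of a cluster. Section \ref{s4} identifies their behaviour under mutation, and Section \ref{s5} completes real elements to clusters. Section \ref{s6} contains the application to quantum loop algebras. The Appendix verifies the axioms for affine quantum Schur algebras.

\section{Based Rings with $R$-matrix Degrees}\label{s2}
In Sections \ref{s2}--\ref{s5}, $R$ is a unique factorization domain with a $\Z$-basis $\B\ni1$ whose structure constants are nonnegative. We write $L\prec f$, and call $L$ a \textbf{constituent} of $f$, if $L\in\B$ occurs in $f\in R$. By positivity, if a product of elements of $\B$ lies in $\B$, then so does every partial product. We put $\U=\{u\in\B\mid u^{-1}\in\B\}$. Multiplication by $u\in\U$ permutes $\B$.

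\subsection{The axioms}
\begin{defn}\label{def:Lambda}
For $\Lambda:\B\times\B\to\Z$, put $\dd(L,L')=\Lambda(L,L')+\Lambda(L',L)$. We call $\Lambda$ an \textbf{$R$-matrix degree} if the following hold.
\begin{itemize}
\item[(R1)] We have $\dd(L,L')\ge0$, with equality if $LL'\in\B$. If $S\prec L_1L_2$, then
\[\Lambda(L,S)\le\Lambda(L,L_1)+\Lambda(L,L_2),\qquad \Lambda(S,L)\le\Lambda(L_1,L)+\Lambda(L_2,L).\]
\item[(R2)] Let $M$ be real and $L\in\B$. Counting with multiplicity, exactly one constituent $S$ of $ML$ has $\Lambda(M,S)=\Lambda(M,L)$, and exactly one has $\Lambda(S,M)=\Lambda(L,M)$. We denote them by $M\nabla L$ and $L\nabla M$. For fixed $M$, each of them determines $L$. If they coincide, then $ML\in\B$.
\end{itemize}
\end{defn}
These properties are known for symmetric quiver Hecke algebras \cite{KKKO15,KKKO18} and for quantum affine algebras at generic $q$ \cite{KKOP}. There $M\nabla L$ is the head of $M\otimes L$.

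We say that $L$ and $L'$ \textbf{commute} if $\dd(L,L')=0$. If $L$ commutes with $L_1$ and $L_2$, and $S\prec L_1L_2$, then adding the two inequalities in (R1) gives
\begin{equation}\label{add}
\dd(L,S)=0,\qquad\Lambda(L,S)=\Lambda(L,L_1)+\Lambda(L,L_2).
\end{equation}
For real $M$ we have $\Lambda(M,M)=0$. By \eqref{add} and (R2), $M$ commutes with $L$ if and only if $ML\in\B$. In particular, a product of commuting real elements is real.

\begin{defn}\label{def:centre}
A \textbf{centre} is a subset $\V\subset\B$ spanning a subring $Z$, such that:
\begin{itemize}
\item[(Z1)] every $V\in\V$ commutes with every $L\in\B$;
\item[(Z2)] for every $V\in\V$ there is $V^*\in\V$ with $1\prec VV^*$;
\item[(Z3)] every real element commuting with all of $\B$ lies in $\V$.
\end{itemize}
\end{defn}
We fix $\Lambda$ and $\V$. By (Z2) and (Z3), $\U$ is the set of real elements of $\V$. Thus frozen variables are understood to be inverted and absorbed into $\U$.

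\subsection{Localization at a real element}
In a $\Z$-graded ring, write $\tp f$ and $\bt f$ for the highest and lowest homogeneous components of $f\ne0$. The \textbf{range} of $f$ is the interval between their degrees, and the \textbf{width} of $f$ is its length. In a domain, $\tp$ and $\bt$ are multiplicative and widths add.

\begin{lem}\label{lem:loc}
Let $M$ be real, and put $\B_M=\{M^{-e}S\mid e\ge0,\ S\in\B,\ \dd(M,S)=0\}$.
\begin{enumerate}
\item $\B_M$ is a basis of $R[M^{-1}]$ with nonnegative structure constants, and the elements of $\B$ have nonnegative coefficients in it. The rule $\deg_M(M^{-e}S)=\Lambda(M,S)$ defines a ring grading.
\item An element $L\in\B$ has width $\dd(M,L)$. Both $\tp L$ and $\bt L$ lie in $\B_M$, and each determines $L$. If $\dd(M,L)>0$, every constituent of $ML$ has smaller width than $L$.
\item If $L\prec f$, then the range of $L$ lies in the range of $f$. Moreover, $R\cap\B_M\subset\B$.
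\item If $M$ divides some $V\in\V$, then $M\in\U$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $S\prec ML$. By (R1), $\dd(M,S)\le\dd(M,L)$. Equality forces $S=M\nabla L=L\nabla M$, and hence $\dd(M,L)=0$. So for $e\ge\dd(M,L)$ all constituents of $M^eL$ commute with $M$. Together with \eqref{add}, this proves (1).

Apply (R2) $e$ times. Exactly one constituent of $M^eL$ has degree $\Lambda(M,L)$, none has larger degree, and this constituent determines $L$. The same holds for the smallest degree $-\Lambda(L,M)$. This proves (2).

The tops of the constituents of $f$ are distinct basis elements, so they cannot cancel. The same holds for the bottoms. This gives the first claim in (3). If $f\in R$ is homogeneous, its constituents therefore lie in $\B_M$, so its expansions in $\B$ and in $\B_M$ agree. This gives the second claim.

For (4), the element $V^*V/M$ is homogeneous and lies in $R$. Its expansion in $\B_M$ contains $M^{-1}$. Hence $M^{-1}\in\B$.
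\end{proof}

\section{Clusters and their Exchange Polynomials}\label{s3}
\begin{defn}
A \textbf{cluster} is a finite family $\x=(x_1,\dots,x_n)$ of pairwise commuting real elements which are pairwise non-associate primes of $R$, such that every $L\in\B$ commuting with all $x_i$ equals $Vx^a$ with $V\in\V$ and $a\in\N^n$.
\end{defn}
Fix a cluster. We call the elements $Vx^a$, with $a\in\Z^n$, its \textbf{terms}. They are pairwise distinct by Lemma \ref{lem:loc}(4), and they form the basis $\B_M$ for $M=x_1\cdots x_n$. Hence
\[R\subset R[M^{-1}]=Z[x_1^{\pm1},\dots,x_n^{\pm1}]=:\cL .\]
In particular $Z$ is factorial. By \eqref{add}, the restriction of $\Lambda$ to the terms with $a\ge0$ extends to a skew-symmetric pairing $\lambda$ on all terms, such that each $\lambda(T,-)$ is a ring grading of $\cL$. We put $\deg_i=\lambda(x_i,-)$. On $R[x_i^{-1}]$ it agrees with $\deg_{x_i}$.

\subsection{The ring attached to one direction}
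Fix $k$, and put
\[\cK=Z[x_i^{\pm1}\mid i\ne k],\qquad R_k=R[x_i^{-1}\mid i\ne k],\qquad I_k=\cK\cap x_kR_k.\]
Let $\B_k$ be the basis of $R_k$ attached by Lemma \ref{lem:loc} to $\prod_{i\ne k}x_i$. For elements of $R_k$, constituents are taken in $\B_k$. Unless stated otherwise, tops, bottoms, ranges and widths refer to $\deg_k$. We call an element of $\cL$ \textbf{balanced} if it is homogeneous for $\lambda(T,-)$ for every term $T\in\cK$. Since the $x_i$ are distinct primes, $R_k\cap R[x_k^{-1}]=R$.

\begin{lem}\label{lem:Bk}
\leavevmode
\begin{enumerate}
\item Each $L\in\B_k$ is balanced. Its top and bottom are terms, and each determines $L$. The range of a constituent of $f\in R_k$ lies in the range of $f$.
\item If $L\in\B_k$ has width $0$, it is a term with nonnegative exponent of $x_k$. Otherwise every constituent of $x_kL$ has smaller width than $L$.
\item Each $L\in\B_k$ lies in $\cK x_k^e$ for some $e\in\Z$, and $e=-1$ occurs.
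\end{enumerate}
\end{lem}
\begin{proof}
After multiplying by a monomial in the $x_i$, $i\ne k$, we may assume that $L\in\B$. Then $L$ is balanced by \eqref{add}. Its top is $x_k^{-e}S$, where $S\prec x_k^eL$ commutes with $x_k$. By \eqref{add}, $S$ also commutes with the other $x_i$, so it is a term. The same applies to the bottom. The rest of (1) and (2) is Lemma \ref{lem:loc}.

For (3), we first show that $R_k\ne\cK[x_k]$. Suppose otherwise, and let $L\in\B$ be arbitrary. Then $\tp L$ lies in $\cK[x_k]=R_k$ and in $R[x_k^{-1}]$, hence in $R\cap\B_{x_k}\subset\B$. Since $L$ and $\tp L$ have the same top, they are equal. So $x_k$ commutes with all of $\B$. Then $x_k\in\U$, which is impossible for a prime.

Choose $L\in\B_k$ outside $\cK[x_k]$. Let $Q\in\cK$ be the coefficient of the lowest power of $x_k$ in $L$. This power is negative, so $Q/x_k\in R_k$. By (1) and (2), $Q/x_k$ cannot have width $0$. As $Q$ is balanced, it contains two terms $T_1,T_2$ such that the grading $\lambda(T_1,-)-\lambda(T_2,-)$ vanishes on $\cK$ but not on $x_k$. Every balanced element is homogeneous for this grading, so it lies in some $\cK x_k^e$. The constituents of $Q/x_k$ have $e=-1$.
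\end{proof}

\begin{pro}\label{pro:P}
There is a balanced prime $P_k\in\cK$ of positive width, lying in $Z[x_i\mid i\ne k]$ and divisible there by no $x_i$, with the following properties.
\begin{enumerate}
\item $I_k=P_k\cK$, and $x_k':=P_k/x_k$ belongs to $\B$ and is not divisible by $x_k$.
\item $R_k=\cK[x_k,x_k']$. The basis $\B_k$ consists of the elements $Tx_k^e$ and $Tx_k'^{\,e}$, where $e\ge0$ and $T$ is a term of $\cK$.
\item The top and the bottom of $P_k$ are monomials in $\x$ multiplied by elements of $\U$.
\end{enumerate}
\end{pro}
\begin{proof}
\textbf{Step 1.} By Lemma \ref{lem:Bk}, $x_k^{-1}I_k$ is spanned by the nonempty set $\B_k\cap\cK x_k^{-1}$. Choose $L_0$ in this set of minimal width $w$. Then $w>0$, and every nonzero element of $I_k$ has width at least $w$.

Write $\tp L_0=Vx^a$. The constituents of $V^*L_0$ have width at least $w$, so they have the same range as $V^*L_0$. Their tops therefore add up, with multiplicities, to $V^*Vx^a$. Hence one of them, say $L_1$, has top $x^a$. Multiply $x_kL_1$ by a Laurent monomial in the $x_i$, $i\ne k$, to get a polynomial $P_k$ divisible by no $x_i$.

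The top of $P_k$ is a unit of $\cK$. So division by $P_k$ reduces any element of $I_k$ to one of width less than $w$, that is, to zero. Thus $I_k=P_k\cK$. This ideal is prime, because $x_k$ is prime in $R_k$. The element $x_k'=P_k/x_k$ lies in $\B_k$ and in $R[x_k^{-1}]$. So it lies in $R\cap\B_k\subset\B$.

\textbf{Step 2.} Suppose that $x_k'/x_k\in R_k$, and let $L$ be a constituent of it. Then $L\in\cK x_k^{-2}$ has width at most $w$. By Lemma \ref{lem:Bk}(2), the constituents of $x_kL$ have width less than $w$. They lie in $\cK x_k^{-1}$, a contradiction. This completes (1).

We claim that $R_k\cap\cK x_k^{-e}=\cK x_k'^{\,e}$ for $e\ge0$. Let $e\ge1$ and $Q/x_k^e\in R_k$ with $Q\in\cK$. Then $Q=P_kQ_1$ with $Q_1\in\cK$, so $x_k'Q_1/x_k^{e-1}\in R_k$. The prime $x_k$ does not divide $x_k'$, so $Q_1/x_k^{e-1}\in R_k$. The claim follows by induction, and hence $R_k=\cK[x_k,x_k']$.

\textbf{Step 3.} Let $T$ be a term of $\cK$, and let $e\ge1$. Each constituent of $Tx_k'^{\,e}$ lies in $\cK x_k'^{\,e}$. So it has width at least $ew$, and hence the same range as $Tx_k'^{\,e}$. The tops of the constituents are distinct terms. With multiplicities, they add up to the single term $T(\tp x_k')^e$. Therefore $Tx_k'^{\,e}\in\B_k$. These elements and the $Tx_k^e$ span $R_k$, which proves (2).

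Finally, write $\bt x_k'=Vx^b$. Since $V^*x_k'\in\B_k$, its bottom $V^*Vx^b$ is a term. So $V^*V=1$, which proves (3).
\end{proof}

We call $P_k$ the \textbf{exchange polynomial} of $\x$ in direction $k$. It has nonnegative coefficients in the basis of terms.

\subsection{Exchange of one variable}
\begin{thm}\label{thm:exchange}
Replacing $x_k$ by $x_k'$ gives a cluster. Up to $\U$, the only real primes commuting with all $x_i$, $i\ne k$, are these $x_i$ together with $x_k$ and $x_k'$.
\end{thm}
\begin{proof}
We first show that $x_i\nmid x_k'$ for $i\ne k$. Otherwise $x_i$ divides $P_k$ in $R$, so $P_k|_{x_i=0}$ is a nonzero element of $I_i$. It is homogeneous for $\deg_i$, because $P_k$ is balanced. But every nonzero element of $I_i$ has positive width for $\deg_i$, a contradiction.

So $x_k'$ is divisible by no $x_i$, and it is prime in $\cL$. Hence it is prime in $R$. By Proposition \ref{pro:P}(2) and Lemma \ref{lem:loc}(3), $x_k'$ is real and commutes with the $x_i$, $i\ne k$.

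Let $L\in\B$ commute with the $x_i$, $i\ne k$. Then $L$ equals $Tx_k^e$ or $Tx_k'^{\,e}$, and the exponents in $T$ are nonnegative by Lemma \ref{lem:loc}(4). For $e\ge1$, the product $x_k'\cdot Tx_k^e=Tx_k^{e-1}P_k$ contains several terms, so it is not in $\B$. Thus the new family is a cluster. If $L$ is real, then the factor $V\in\V$ of $T$ is real, so $V\in\U$. This gives the last claim.
\end{proof}

\begin{pro}\label{pro:shape}
There are a skew-symmetrizable integer matrix $B=(b_{ik})$ and polynomials $p_k(y)=\sum_{s=0}^{d_k}z_{k,s}y^s$, with $d_k\ge1$, $z_{k,s}\in\N\V$ and $z_{k,0},z_{k,d_k}\in\U$, such that
\begin{equation}\label{exch}
P_k=p_k(\hat y_k)\prod_ix_i^{\,d_k[-b_{ik}]_+},\qquad\hat y_k=\prod_ix_i^{b_{ik}}.
\end{equation}
\end{pro}
\begin{proof}
Let $T_k^+$ and $T_k^-$ be the top and bottom of $P_k$, and let $w_k>0$ be its width. For a term $T$ of $P_k$, put $h(T)=\deg_kT-\deg_kT_k^-$. Let $a(T)\in\Z^n$ be the difference of the exponent vectors of $T$ and $T_k^-$. Since $P_k$ is balanced, any term $Vx^c$ satisfies
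\[\lambda(Vx^c,T)-\lambda(Vx^c,T_k^-)=c_k\,h(T).\]
Using this for $P_j$ and for $P_k$, we compute
\[\lambda(T,T_j^+)-\lambda(T,T_j^-)-\lambda(T_k^-,T_j^+)+\lambda(T_k^-,T_j^-)\]
in two ways. By skew-symmetry of $\lambda$, we get $a_j(T)\,w_j=-a_k(T_j^+)\,h(T)$.

So $a_j(T)=\beta_{jk}h(T)$, where $\beta_{jk}=-a_k(T_j^+)/w_j$ does not depend on $T$. Taking $T=T_k^+$ shows that $\beta_{jk}=-\beta_{kj}$. Let $h_k$ be the greatest common divisor of the $h(T)$, and put $d_k=w_k/h_k$ and $b_{jk}=h_k\beta_{jk}$. Then $b_{jk}$ is an integer combination of the $a_j(T)$, and $h_jb_{jk}=-h_kb_{kj}$. Collecting the terms with $h(T)=sh_k$ gives \eqref{exch}.
\end{proof}

\section{Mutation of Clusters}\label{s4}
A \textbf{generalized seed} over $Z$ is a triple $(\x,B,\mathbf p)$. Here $\x$ is algebraically independent over $Z$, the matrix $B$ is skew-symmetrizable, and $p_k\in Z[y]$ has degree $d_k\ge1$ and extreme coefficients in $\U$. Define $P_k$ by \eqref{exch}. The \textbf{mutation} at $k$ replaces $x_k$ by $P_k/x_k$, and replaces $B$ and $\mathbf p$ by
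\[b_{ij}'=\begin{cases}-b_{ij}&\text{if }k\in\{i,j\},\\ b_{ij}+d_k\bigl([-b_{ik}]_+b_{kj}+b_{ik}[b_{kj}]_+\bigr)&\text{otherwise,}\end{cases}\]
\[p_k'(y)=y^{d_k}p_k(1/y),\qquad p_j'(y)=p_j(u_jy)\quad(j\ne k).\]
Here $u_j=z_{k,0}^{\,b_{kj}}$ if $b_{kj}\le0$, and $u_j=z_{k,d_k}^{\,b_{kj}}$ if $b_{kj}\ge0$.

When all extreme coefficients equal $1$, this is the mutation of \cite{CS}, in the form of \cite{NR} that does not require reciprocal polynomials. The \textbf{upper generalized cluster algebra} is the intersection of the rings $Z[\x^{\pm1}]$ over all seeds obtained by mutations.

We call a seed \textbf{adapted} if $\x$ is a cluster and each $P_k$ is, up to $\U$, its exchange polynomial. By Proposition \ref{pro:shape}, every cluster belongs to an adapted seed.

\begin{thm}\label{thm:mutation}
Every mutation of an adapted seed is adapted. The upper generalized cluster algebra of an adapted seed is $R$.
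\end{thm}
\begin{proof}
Mutate at $k$, and denote the new data by primes. By Theorem \ref{thm:exchange}, $\x'$ is a cluster, and $P_k'=P_k=x_k'x_k$ is its exchange polynomial in direction $k$. Let $j\ne k$. Substituting the definitions gives
\[\hat y_j'=\hat y_j\,\hat y_k^{\,d_k[b_{kj}]_+}\,p_k(\hat y_k)^{-b_{kj}}.\]
We work in the localization of $R$ at the prime $x_j$. There $x_k'$ and the $x_i$, $i\ne j$, are units. If $b_{kj}<0$, then $\hat y_k\equiv0$ modulo $x_j$. If $b_{kj}>0$, then $\hat y_k^{-1}\equiv0$. In every case $u_j\hat y_j'\equiv\hat y_j$. Hence $p_j'(\hat y_j')\equiv p_j(\hat y_j)\equiv0$, so $x_j$ divides $P_j'$ in $R$.

Next we show that $P_j'$ is prime in $Z[\x'^{\pm1}]$. Let $g$ be the greatest common divisor of the $j$-th column of $B$. It is unchanged by mutation. If $g=0$, then $P_j'=P_j\in Z$ is prime. If $g>0$, primality of $P_j$ means that $p_j(y^g)$ is prime in $Z[y^{\pm1}]$. Since $g$ divides $b_{kj}$, the element $u_j$ is a $g$-th power in $\U$. So $p_j'(y^g)$ is prime too, as required.

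By Proposition \ref{pro:P}(1), $P_j'$ is a unit multiple of the exchange polynomial of $\x'$ in direction $j$. Neither polynomial is divisible by a variable, so the unit lies in $Z$. If $g>0$, comparing the coefficients of an extreme monomial shows that it lies in $\U$. If $g=0$, then $P_j'/x_j=P_j/x_j\in\B$, and Proposition \ref{pro:P}(2) shows that the unit and its inverse lie in $\V$. So the new seed is adapted.

Thus $R$ is contained in the Laurent ring of every seed. Conversely, an element of $\cL=R[x_1^{-1},\dots,x_n^{-1}]$ can have poles only at the primes $x_k$. If it is also Laurent in the $k$-th adjacent cluster, it has no pole at $x_k$, because $x_k\nmid x_k'$. So the intersection is $R$.
\end{proof}

\section{Completion of Real Elements}\label{s5}
For real $M$, let $G_M=\{g\in\B_M\mid g^{-1}\in\B_M\}$. This is a group, and multiplication by its elements permutes $\B_M$. We call $M$ \textbf{complete} if $\B_M=\V G_M$.

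\begin{lem}\label{lem:complete}
If $M$ is complete, then its prime factors, suitably normalized, form a cluster $\x$. Moreover $G_M=\{ux^a\mid u\in\U,\ a\in\Z^n\}$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:loc}(3), $G_M\cap R^\times=\U$. So $G_M/\U$ embeds in the free abelian group on the prime factors of $M$. Lift a basis of $G_M/\U$ to $g_1,\dots,g_n$.

Suppose that $Vg=V_1$ with $g\in G_M$ and $V,V_1\in\V$. Then $g$ occurs in $V^*V_1\in Z$, so $g\in\V$. Likewise $g^{-1}\in\V$, so $g\in\U$. The elements $Vg^a$ are therefore distinct, and $R[M^{-1}]=Z[g_1^{\pm1},\dots,g_n^{\pm1}]$ is a Laurent polynomial ring.

Each prime factor of $M$ is a unit of this ring. So it is associate in $R$ to an element of $G_M\cap R\subset\B$. Let $\x$ consist of one such element for each prime factor. All monomials in $\x$ lie in $G_M\cap R\subset\B$, so the $x_i$ are real and commute. By unique factorization, they generate $G_M/\U$. If $L\in\B$ commutes with all $x_i$, then it commutes with $M$. So $L=Vx^a$, and $a\ge0$ by Lemma \ref{lem:loc}(4).
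\end{proof}

\begin{thm}\label{thm:completion}
Suppose that a cluster exists. Then every real element is, up to $\U$, a monomial in some cluster. The clusters are the maximal commuting families of non-associate real primes, and they all have the same size.
\end{thm}
\begin{proof}
Let $\x$ be a cluster and let $M$ be real. Take tops with respect to $\deg_M$, and put $t_i=\tp x_i$. For $a\ge0$ we have $t^a=\tp(x^a)\in\B_M$. Choose $e$ so large that all $m_i=M^et_i$ lie in $R$. By Lemma \ref{lem:loc}(3), all monomials in $M$ and the $m_i$ lie in $\B$. So $M'=M\prod_im_i$ is real, and $M$ and the $t_i$ lie in $G_{M'}$.

We claim that $M'$ is complete. Let $S\in\B$ commute with $M'$, and hence with $M$ and each $m_i$. For large $a$, the product $x^aS$ is a nonnegative sum of terms $Vx^b$ with $b\ge0$. The elements $S$ and $V$ are homogeneous. Taking tops, we find that $t^aS$ is a nonnegative sum of elements $Vt^b$ of $\B_M$. But $t^aS$ itself lies in $\B_M$. So $S=Vt^{b-a}$ for some $V$ and $b$, which proves the claim. Lemma \ref{lem:complete} now gives the first assertion.

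Apply this to the product of a finite commuting family of non-associate real primes. The family is then contained in a cluster, up to $\U$. Each cluster is a maximal family by definition, and its size is the transcendence degree of $R$ over $Z$.
\end{proof}

\section{Application to Quantum Loop Algebras at Roots of Unity}\label{s6}
\subsection{Characters and Frobenius pull-backs}
Let $\mathfrak g$ be simple and simply-laced of rank $r$, with Weyl group $W$. Write $i\sim j$ for adjacent nodes, and fix a bipartition $\xi_i\in\{0,1\}$. Let $\varepsilon^2$ have order $\ell\ge2$. As in \cite{ALL}, we choose $\varepsilon$ with $\varepsilon^{\ell^2}=1$.

We use variables $Y_{i,p}$ with $p\in\Z/2\ell$ and $p\equiv\xi_i\pmod2$, and put $\mathbf Y_i=\prod_pY_{i,p}$. Let $\cC$ be the category of finite-dimensional $U_\varepsilon^{\rm res}(L\mathfrak g)$-modules whose composition factors $L(m)$ have highest monomials $m$ in these variables. We use the following results of \cite{CP,FM02}.
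\begin{itemize}
\item[(F1)] The $\varepsilon$-character embeds $K_0(\cC)$ in $\Z[Y_{i,p}^{\pm1}]$, and $q$-characters specialize to $\varepsilon$-characters. Simple modules are classified by dominant monomials. Hence $K_0(\cC)$ is a polynomial ring in the specializations of the fundamental modules.
\item[(F2)] If $m^1$ is a monomial in the $\mathbf Y_i$, and $m^0$ is divisible by no $\mathbf Y_i$, then $L(m^0m^1)\cong L(m^0)\otimes L(m^1)$. The \textbf{Frobenius pull-backs} $L(m^1)$ have as characters the irreducible characters of $\mathfrak g$ in the variables $\mathbf Y_i$. They span the subring $Z_G=\Z[\mathbf Y_i^{\pm1}]^W$.
\end{itemize}

\subsection{Type $A$}
Let $\mathfrak g=\mathfrak{sl}_N$ and $\xi_i\equiv i-1$. Let $\cS$ be the corresponding monoidal category of modules over the affine quantum Schur algebras, described in the Appendix. Its simple objects are the simple polynomial modules of quantum affine $\mathfrak{gl}_N$ at $\varepsilon$ whose spectral parameters lie in one coset of $\varepsilon^{2\Z}$. We use the following from \cite{FMgl,Fu}.
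\begin{itemize}
\item[(F3)] $K_0(\cS)$ is a polynomial ring in the fundamental classes $a_{c,s}$, where $c\in\Z/\ell$ and $1\le s\le N$. The modules $f_c=a_{c,N}$ are one-dimensional. Restriction $\cS\to\cC$ is monoidal and preserves simplicity. Every simple object of $\cC$ lifts, uniquely up to Laurent monomials in the $f_c$.
\end{itemize}
Put $R=K_0(\cS)[f_c^{-1}]$. Let $\B$ consist of the simple classes multiplied by Laurent monomials in the $f_c$. These monomials form $\U$. Let $\V\subset\B$ be the set of lifts of Frobenius pull-backs. A product of elements of $\B$ lies in $\B$ if and only if its restriction is simple.

\begin{lem}
The ring $R$ has an $R$-matrix degree, and $\V$ is a centre.
\end{lem}
\begin{proof}
The first assertion is Proposition \ref{pro:app}. By (F2), each $V\in\V$ commutes with the vector representations $a_{c,1}$. Up to $\U$, every element of $\B$ is a constituent of a product of these. So \eqref{add} gives (Z1). Property (Z2) holds because dual characters exist in $Z_G$. The category $\cC$ is closed under duals. If a real $M$ commutes with everything, then over $\mathfrak{sl}_N$ its product with its dual is simple and contains the trivial module. So $M\in\U$, which gives (Z3).
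\end{proof}

To find a complete element we use minors, of the kind that appear in the seeds for periodic band matrices in \cite{GSV}. Let $\mathcal P=\Z[a_{c,s}\mid c\in\Z/\ell,\ s\ge1]$. Following \cite{FMgl}, view it as the ring of functions of the periodic lower unitriangular $\Z\times\Z$ matrix $\mathbf A$ with $\mathbf A_{c,c-s}=a_{c,s}$. It is graded by \textbf{content} $\nu\in\N^{\Z/\ell}$, where $a_{c,s}$ has the residues $c,c-1,\dots,c-s+1$.

Let $E_c$ be the sum of the matrix units $E_{i,i-1}$ with $i\equiv c\pmod\ell$. For $N'\ge1$, define $\chi_{N'}:\mathcal P\to\Z[X_{t,c}]$ by the substitution
\[\mathbf A\mapsto\prod_{t=1}^{N'}\Bigl(1+\sum_cX_{t,c}E_c\Bigr).\]
After putting $X_{t,c}=Y_{t,2c+t-1}/Y_{t-1,2c+t}$, with $Y_{0,p}=Y_{N',p}=1$, this is the $\varepsilon$-character for $\mathfrak{sl}_{N'}$. We write $g\ge0$ if all $\chi_{N'}(g)$ have nonnegative coefficients. It suffices to check this for one $N'\ge\deg g$.

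For a partition $\mu$ with conjugate $\mu'$, and $c_0\in\Z$, put
\[s_{\mu,c_0}=\det\bigl(\mathbf A_{c_0+i-1,\ c_0+j-1-\mu'_j}\bigr)_{1\le i,j\le\mu_1}.\]
By the Jacobi--Trudi formula, $\chi_{N'}(s_{\mu,c_0})=\sum_T\prod_\square X_{T(\square),c(\square)}$. The sum is over semistandard tableaux, and the box in row $i$ and column $j$ has residue $c(\square)=c_0+j-i$. This is the character of a specialized evaluation module \cite{FMgl}.

Let $\mu^{(j)}=(j,\ j-(\ell-1),\ j-2(\ell-1),\dots)$. It has $h_j=\lceil j/(\ell-1)\rceil$ parts. Put $\Delta_{j,c}=s_{\mu^{(j)},\,c-j+1}$ and $\Delta_{0,c}=1$.

\begin{lem}\label{lem:ind}
A monomial $f=\prod_j\Delta_{j,c}^{e_j}$ is not a sum of two nonzero elements $g,g'\ge0$ of $\mathcal P$.
\end{lem}
\begin{proof}
For $g\ne0$, let $\epsilon(g)$ and $\epsilon^*(g)$ be the degrees in $\tau$ of $g(\mathbf A(1+\tau E_c))$ and $g((1+\tau E_c)\mathbf A)$. Both are additive on products. If $g\ge0$, the coefficients of these polynomials are again $\ge0$. We claim that, for $g$ of content $\nu$,
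\begin{equation}\label{jump}
\epsilon(g)+\epsilon^*(g)\ge\langle\nu\rangle:=2\nu_c-\nu_{c-1}-\nu_{c+1}.
\end{equation}
This is a polynomial form of a known inequality for crystals; compare \cite{LV}.

Write $\mathbf A=\mathbf A'(1+tE_c)$ with $\mathbf A'_{c,c-1}=0$. The group $SL_2$, embedded periodically in the positions $\{c-1,c\}$, acts on the matrices $\mathbf A'$ by conjugation. A function of $\mathbf A'$ of content $\nu'$ has weight $\langle\nu'\rangle$. Regard the polynomials in $t$ of degree at most $\epsilon(g)$ as the simple $\mathfrak{sl}_2$-module with lowering operator $\partial_t$. Left multiplication by $1+\tau E_c$ is then generated by the lowering operator of the tensor product. In this tensor product $g$ has weight $\langle\nu\rangle-\epsilon(g)$. This proves \eqref{jump}.

Let $j\ge1$. Every row of $\Delta_{j,c}$ ends in a removable box of residue $c$, and no addable box has residue $c$. By the tableau formula, $\epsilon(\Delta_{j,c})=h_j$, with leading coefficient $\Delta_{j-1,c-1}$. Also $\epsilon^*(\Delta_{j,c})$ is $1$ if the corner box has residue $c$, and $0$ otherwise. For any partition, $\langle\nu\rangle$ equals this last number plus the number of removable boxes of residue $c$, minus the number of addable ones. So equality holds in \eqref{jump} for $\Delta_{j,c}$, and hence for $f$.

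Suppose that $f=g+g'$ as in the statement. Then $g$ and $g'$ have the content of $f$, and their values of $\epsilon$ and $\epsilon^*$ are at most those of $f$. By \eqref{jump}, $\epsilon(g)=\epsilon(g')=\epsilon(f)$. Taking leading coefficients gives a decomposition of the same kind for $\prod_j\Delta_{j-1,c-1}^{e_j}$. By induction, $1$ is a sum of two positive integers, a contradiction.
\end{proof}

\begin{pro}\label{pro:init}
Let $n=(N-1)(\ell-1)$. Then $\Delta_{1,0}\cdots\Delta_{n,0}$ is a simple class in $K_0(\cC)$, and its lifts to $\B$ are real and complete.
\end{pro}
\begin{proof}
Let $f$ be a monomial in $\Delta_{1,0},\dots,\Delta_{n,0}$, and choose $N'>\max(N,\deg f)$. Then $f$ is the class of a module for $\mathfrak{sl}_{N'}$. Monomials in the $X_{t,c}$ of degree $\deg f$ remain distinct as monomials in the $Y_{t,p}$. So by (F1), each composition factor has character $\chi_{N'}(g)$ for some $g\ge0$ in $\mathcal P$. By Lemma \ref{lem:ind}, the module is simple.

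Take the sum of its weight spaces that differ from the highest weight by roots of $\mathfrak{sl}_N$. By the triangular decomposition, this is a simple $U_\varepsilon^{\rm res}(L\mathfrak{sl}_N)$-module. Its character is $\chi_N(f)$. So all monomials in the $\Delta_{j,0}$, $j\le n$, are simple classes in $K_0(\cC)$.

The highest monomial of $\Delta_{j,0}$ is $y_1\cdots y_j$, where $y_i=Y_{h_i,\,3-2i-h_i}$ comes from the $i$-th column from the right. For each $s<N$, the $y_i$ with $h_i=s$ are all but one of the $\ell$ variables $Y_{s,p}$. Hence every dominant monomial is a monomial in the $\mathbf Y_s$ times a Laurent monomial in the $y_i$.

Let $L$ be a simple class commuting with all $\Delta_{j,0}$. Then there are monomials $f,f'$ in the $\Delta_{j,0}$, and a Frobenius pull-back $V$, such that $Lf$ and $Vf'$ have the same highest monomial. Both are simple, so they are equal. This proves completeness.
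\end{proof}

By Lemma \ref{lem:complete}, $R$ has a cluster. Restriction to $\mathfrak{sl}_N$ sends $\U$ to $1$. So it turns adapted seeds into seeds over $Z_G$ with $z_{k,0}=z_{k,d_k}=1$, compatibly with mutation. We call these the \textbf{adapted seeds of $\cC$}. Their variables are algebraically independent over $Z_G$, since distinct terms with $a\ge0$ restrict to distinct simple classes unless they differ by $\U$.

\begin{thm}\label{thm:A}
Let $\mathfrak g=\mathfrak{sl}_N$. Every adapted seed of $\cC$ has rank $(N-1)(\ell-1)$ and upper generalized cluster algebra $K_0(\cC)$. The real simple classes are exactly the cluster monomials of these seeds.
\end{thm}
\begin{proof}
The last statement follows from Theorem \ref{thm:completion}, and the rank is the transcendence degree over $Z_G$. By Theorem \ref{thm:mutation}, $K_0(\cC)$ lies in the Laurent ring of each adapted seed.

For the reverse inclusion we argue as in \cite{GLS}. The restricted exchange polynomials are not units of the Laurent ring. So a Laurent monomial in a cluster which lies in $K_0(\cC)$ has nonnegative exponents, as one sees in the adjacent seeds. Any divisor of a cluster variable is, up to sign, such a monomial. Hence cluster variables are prime in the polynomial ring $K_0(\cC)$. The variables $x_k$ and $x_k'$ restrict to different simple classes. The last paragraph of the proof of Theorem \ref{thm:mutation} now applies.
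\end{proof}

The next example shows that one mutation class does not suffice. An example in type $A_3$ is also used in \cite{ALL}, to explain why upper algebras are needed.

\begin{exm}\label{ex}\rm
Let $N=4$ and $\ell=2$. Write $a_s=a_{0,s}$ and $a_s'=a_{1,s}$ in $K_0(\cC)$. The elements $x_j=\Delta_{j,0}$ are
\[x_1=a_1,\qquad x_2=a_1a_2'-a_3,\qquad x_3=a_3x_2-a_1^2.\]
They are irreducible, so they form a cluster. The fundamental Frobenius pull-backs $z_s$ are given by the determinant formula of \cite{FMgl}:
\[\sum_{s=0}^4(-1)^sz_st^s=(1+a_2t+t^2)(1+a_2't+t^2)-t(a_1+a_3t)(a_1'+a_3't).\]
At $t=-x_2/x_1$ we have $a_1+a_3t=-x_3/x_1$ and $1+a_2't+t^2=-x_3/x_1^2$. Together with two direct computations, this gives
\[x_1\mid x_2^2+x_3,\qquad x_2\mid x_1^2+x_3,\qquad x_3\ \Big|\ \sum_{s=0}^4z_sx_2^sx_1^{4-s}.\]
The quotients are Laurent in the adjacent seeds, so these three polynomials are divisible by the exchange polynomials. They are irreducible, and hence equal to the exchange polynomials. Therefore $(d_1,d_2,d_3)=(1,1,4)$ and
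\[B=\pm\begin{pmatrix}0&-2&1\\2&0&-1\\-1&1&0\end{pmatrix}.\]
Every mutation sends $B$ to $-B$.

Grade $K_0(\cC)$ by giving $a_1,a_3$ degree $1$, giving $a_1',a_3'$ degree $-1$, and giving $a_2,a_2'$ degree $0$. The $z_s$ have degree $0$, and $(x_1,x_2,x_3)$ has degrees $(1,1,2)$. These degrees are preserved by every mutation. But $a_1'$ is real, being a spectral shift of $a_1$, and it has degree $-1$. So $x_1x_2x_3$ and $a_1'$ are not cluster monomials in the same mutation class.
\end{exm}

\subsection{Types $D$ and $E$}
We find the obstruction in the action of $W$ on a divisor class group. Let $r\ge2$, put $\cY=\C[Y_{i,p}^{\pm1}]$ and $K=\Frac\cY$, and let $\mathcal R=\C\otimes K_0(\cC)\subset\cY$. For $p\not\equiv\xi_i$, put
\begin{gather*}
c_{i,p}=\prod_{j\sim i}Y_{j,p},\qquad A_{i,p}=\frac{Y_{i,p-1}Y_{i,p+1}}{c_{i,p}},\qquad\phi_{i,p}=Y_{i,p-1}+\frac{c_{i,p}}{Y_{i,p+1}},\\
\Sigma_{i,p}=\sum_{e=0}^{\ell-1}A_{i,p}^{-1}A_{i,p-2}^{-1}\cdots A_{i,p-2e+2}^{-1},\qquad\mathbf A_i=\prod_pA_{i,p}.
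\end{gather*}
Since $i$ has a neighbour, the $A_{i,p}$ are part of a coordinate system on the torus. So for fixed $i$, the $\Sigma_{i,p}$ are pairwise non-associate primes of $\cY$. They satisfy
\begin{equation}\label{sig}
\Sigma_{i,p}-A_{i,p}^{-1}\Sigma_{i,p-2}=1-\mathbf A_i^{-1}.
\end{equation}

Let $\cY_i$ be the subring generated by the $\phi_{i,p}$ and the $Y_{j,q}^{\pm1}$ with $j\ne i$. It is a polynomial ring over a Laurent polynomial ring. Then $\mathcal R=\bigcap_i\cY_i$. Indeed, the inclusion $\subset$ is the specialization of the corresponding statement for $q$-characters \cite{FM01}. For $\supset$, a monomial of maximal weight in an element of the intersection is dominant, so we can subtract simple characters until nothing remains.

Inoue \cite{In} proved that the following formulas define an action of $W$ on $K$; see also \cite{IY}:
\[s_i(Y_{i,p+1})=Y_{i,p+1}A_{i,p}^{-1}\frac{\Sigma_{i,p-2}}{\Sigma_{i,p}},\qquad s_i(Y_{j,q})=Y_{j,q}\quad(j\ne i).\]
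By \eqref{sig}, $s_i$ fixes $\cY_i$. On the field $E=\C(\mathbf Y_1,\dots,\mathbf Y_r)$ the action is the usual faithful one, since $s_i(\mathbf Y_i)=\mathbf Y_i\mathbf A_i^{-1}$.

\begin{lem}\label{lem:inv}
We have $\cY\cap K^{s_i}=\cY_i$. Hence $\cY\cap K^W=\mathcal R$.
\end{lem}
\begin{proof}
Apply the relation $Y_{i,p-1}=\phi_{i,p}-c_{i,p}/Y_{i,p+1}$ once around the cycle. This gives a quadratic equation over $\cY_i$ for each $Y_{i,q}$. Its leading coefficient is the continuant of $\ell-1$ consecutive $\phi_{i,p}$, which is a monomial times one of the $\Sigma_{i,p}$. Any one $Y_{i,q}$ determines the others. Hence $K^{s_i}=\Frac\cY_i$. Moreover, $\operatorname{Spec}\cY\to\operatorname{Spec}\cY_i$ is quasi-finite outside the common zero set of the $\Sigma_{i,p}$, which has codimension at least $2$.

An $s_i$-invariant monomial involves no $Y_{i,q}$. So a prime $\pi$ of $\cY_i$ is not a unit of $\cY$. Any component of its zero set in $\operatorname{Spec}\cY$ therefore dominates the divisor $\{\pi=0\}$. Hence an element of $\cY\cap\Frac\cY_i$ has no pole along $\pi$.
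\end{proof}

\begin{pro}\label{pro:Cl}
The ring $\cO=E\otimes_{Z_G}K_0(\cC)$ is a smooth domain over $E$. Its class group is isomorphic, as a $W$-module, to the weight lattice of $\mathfrak g$.
\end{pro}
\begin{proof}
\textbf{Step 1.} Let $\cY_E=E\cY$. It is the localization of $\cY$ at the nonzero elements of $\C\otimes Z_G$, and it is a Laurent polynomial ring over $E$ in $r(\ell-1)$ variables. Put $\cO_i=E\cY_i$. Lemma \ref{lem:inv} and Galois descent give
\[\cO=\bigcap_{w\in W}w\cY_E,\qquad\cO_i=\cY_E\cap s_i\cY_E.\]
Both rings are smooth over $E$, since they are finite separable base changes of localizations of polynomial rings.

Clearly $\Frac\cO_i=K$. Also $\Frac\cO=K$, for the following reason. The field $K$ is algebraic over $\Frac\cO$. So each prime divisor of each $w\cY_E$ contains a nonzero element of $\cO$. An element of $K$ has poles along only finitely many such divisors, and these poles can be cleared by an element of $\cO$.

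\textbf{Step 2.} The determinant of $(\partial\phi_{i,p}/\partial\log Y_{i,q})$ is $\pm(\mathbf Y_i-s_i\mathbf Y_i)$. So $s_i$ changes the sign of $\bigwedge d\log Y_{j,q}$. It also changes the sign of $\bigwedge d\log\mathbf Y_j$. Hence the logarithmic volume form $\omega$ of $\cY_E$ over $E$ is $W$-invariant.

Call a divisorial valuation of $K/E$ \emph{neutral} if $\omega$ has order $0$ along it. The prime divisors of the rings $w\cY_E$ are neutral. By Step 1, the prime divisors of $\cO$ and of $\cO_i$ are among these. So $\omega$ generates the canonical module of each of $\cY_E$, $\cO_i$ and $\cO$. On a smooth variety, exceptional divisors have positive discrepancy. Therefore a neutral valuation which is nonnegative on one of these rings is a prime divisor of it.

Put $v_{i,p}=\ord_{\Sigma_{i,p}}\circ s_i$. Then
\begin{equation}\label{val}
v_{i,p}(Y_{i,p+1})=-1,\qquad v_{i,p}(Y_{i,p+3})=1,
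\end{equation}
and $v_{i,p}$ vanishes on the other variables. Every other prime divisor of $s_i\cY_E$ vanishes on all variables, so it is a prime divisor of $\cY_E$. Thus the prime divisors of $\cO_i$ are those of $\cY_E$ together with the $v_{i,p}$. This set is stable under $s_i$.

\textbf{Step 3.} We show that $v\circ s_j=v$ for $v=v_{i,p}$ and $j\ne i$. Grade $\cY$ by pairing weights with the $j$-th fundamental coweight. This grading is compatible with $s_i$, and $\Sigma_{i,p}$ is homogeneous. The monomials of $\Sigma_{j,q}$ have distinct degrees. So $v(\Sigma_{j,q})$ is the minimum of $v$ on these monomials.

If $j\not\sim i$, then $v(A_{j,q})=v(\Sigma_{j,q})=0$, and $s_j$ fixes the $\phi_{i,q}$. If $j\sim i$, then $v(A_{j,q}^{-1})=v(Y_{i,q})$, and \eqref{val} gives
\begin{equation}\label{val2}
v(\Sigma_{j,q})=-\delta_{q,p+1}.
\end{equation}
In both cases $v(s_jY_{j,q})=0$ for all $q$. So $v\circ s_j$ agrees with $v$ on all variables.

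Let $j\sim i$. For $q\ne p+2$, both summands of $\phi_{i,q}$ have nonnegative value, so $v(s_j\phi_{i,q})\ge0$. For $q=p+2$, equation \eqref{sig} gives
\[s_j\phi_{i,p+2}-\phi_{i,p+2}=-\frac{c_{i,p+2}}{Y_{i,p+3}}\cdot\frac{1-\mathbf A_j^{-1}}{\Sigma_{j,p+1}}.\]
The right side has value $0$, so again $v(s_j\phi_{i,q})\ge0$.

Thus, for every $j\ne i$, the valuation $v\circ s_j$ is neutral and nonnegative on $\cO_i$. By Step 2 it is a prime divisor of $\cO_i$, and by \eqref{val} it equals $v$.

\textbf{Step 4.} By Steps 2 and 3, the prime divisors of $\cY_E$ together with all the $v_{i,p}$ form a $W$-stable set. So this is the set of prime divisors of $\cO$. The ring $\cY_E$ is factorial, and $\operatorname{div}Y_{i,p+1}=v_{i,p-2}-v_{i,p}$. Hence $\Cl(\cO)$ is free on the classes $\varpi_i=[v_{i,p}]$.

By Step 3, $s_j\varpi_i=\varpi_i$ for $j\ne i$. The class $s_i\varpi_i$ is that of the divisor $\ord_{\Sigma_{i,p}}$. Computing $\operatorname{div}\Sigma_{i,p}$ from \eqref{val2}, with the roles of the nodes exchanged, we get $s_i\varpi_i=m\varpi_i+\sum_{j\sim i}\varpi_j$ for some integer $m$. Since $s_i^2=1$, we have $m=-1$. This is the action of $W$ on the weight lattice.
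\end{proof}

\begin{thm}\label{thm:DE}
Let $\mathfrak g$ be of type $D_r$ with $r\ge4$, or of type $E_6$, $E_7$ or $E_8$. There are no elements $x_1,\dots,x_n\in K_0(\cC)$, algebraically independent over $Z_G$, with $K_0(\cC)\subset Z_G[x_1^{\pm1},\dots,x_n^{\pm1}]$.
\end{thm}
\begin{proof}
Suppose that such elements exist. Then $\cO[x_1^{-1},\dots,x_n^{-1}]=E[x_1^{\pm1},\dots,x_n^{\pm1}]$. Let $\Pi$ be the finite set of prime divisors of $\cO$ containing $x_1\cdots x_n$. We have an exact sequence of $W$-modules
\[\Z^n\longrightarrow\Z[\Pi]\longrightarrow\Cl(\cO)\longrightarrow0,\]
where $W$ acts trivially on $\Z^n$. By Proposition \ref{pro:Cl}, $\Q[\Pi]$ is the sum of the reflection representation and some trivial representations. So $W$ acts faithfully on an orbit of size $r+1$, and $|W|\le(r+1)!$. This is false in types $D$ and $E$.
\end{proof}

\appendix
\section{Proofs by Adaptation to Affine Quantum Schur Algebras}
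We adapt the arguments of \cite{KKKO15,KKKO18} to roots of unity. Put $q=\varepsilon^2$. The affine Hecke algebra $\mathcal H_m$ has generators $T_i$ and $X_j^{\pm1}$, with $(T_i+1)(T_i-q)=0$ and $T_iX_iT_i=qX_{i+1}$. It acts on $\Omega^{\otimes m}$, where $\Omega=\C^N[X^{\pm1}]$. The affine quantum Schur algebra $S_m$ is the commutant of this action; see \cite{Fu}.

The commutant of $\mathcal H_m\otimes\mathcal H_n$ is $S_m\otimes S_n$. The inclusion $S_{m+n}\subset S_m\otimes S_n$ defines the tensor product. It is compatible with the action of the Hopf algebra $U=U_\varepsilon^{\rm res}(L\mathfrak{sl}_N)$. The category $\cS$ consists of the finite-dimensional modules whose composition factors occur in tensor products of the $a_{c,1}$.

Symmetric Laurent polynomials in the $X_j$ act on a simple module $L$ by evaluation at a multiset of nonzero numbers. These multisets add under tensor products. Let $c(L,L')$ be the number of pairs $(a,b)$, taken from the multisets of $L$ and $L'$, with $b=qa$.

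The elements $\varphi_i=T_i(X_i-X_{i+1})+(q-1)X_{i+1}$ satisfy the braid relations and interchange $X_i$ with $X_{i+1}$. Also $\varphi_i^2=(qX_i-X_{i+1})(qX_{i+1}-X_i)$. Take the product of the $\varphi_i$ along the permutation that exchanges blocks of sizes $m$ and $n$. It commutes with $S_{m+n}$ and intertwines $\mathcal H_m\otimes\mathcal H_n$ with $\mathcal H_n\otimes\mathcal H_m$. So it is the flip composed with an element of $S_m\otimes S_n$.

Twist the first factor by $z$, using the grading with $\deg X_j=1$. We obtain intertwiners
\[\mathbf R_{L,L'}(z):L_z\otimes L'\longrightarrow L'\otimes L_z,\]
which are Laurent polynomials in $z$ and are natural in both modules. By the braid relations, $\mathbf R_{L,L'\otimes L''}=(1\otimes\mathbf R_{L,L''})(\mathbf R_{L,L'}\otimes1)$, and likewise in the first argument. For simple modules, $\mathbf R_{L',L}(z^{-1})\mathbf R_{L,L'}(z)$ is a nonzero scalar vanishing at $z=1$ to order $c(L,L')+c(L',L)$.

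Let $o(L,L')$ be the order of vanishing of $\mathbf R_{L,L'}$ at $z=1$. Its leading coefficient is a nonzero morphism $\mathbf r_{L,L'}:L\otimes L'\to L'\otimes L$. We put
\[\Lambda(L,L')=c(L,L')-o(L,L').\]

\begin{lem}\label{lem:sand}
Let $L$ be simple. If $\alpha:X\to L\otimes Y$ and $\beta:X'\otimes L\to Y'$ are nonzero, then $(\beta\otimes1)(1\otimes\alpha)\ne0$. The mirror statement also holds.
\end{lem}
\begin{proof}
The left tensor components of $\alpha(X)$ span the image of the adjoint $U$-linear map $X\otimes Y^*\to L$. By (F3), $L$ is simple over $U$, so they span $L$. If the composite were zero, then $\beta$ would be zero.
\end{proof}

\begin{pro}\label{pro:app}
The function $\Lambda$ extends to an $R$-matrix degree on $K_0(\cS)[f_c^{-1}]$.
\end{pro}
\begin{proof}
The formula for the composite of two $R$-matrices shows that $\dd(L,L')\ge0$, with equality exactly when $\mathbf r_{L',L}\mathbf r_{L,L'}\ne0$. This holds if $L\otimes L'$ is simple. If $S$ is a composition factor of $L_1\otimes L_2$, naturality gives $o(L,S)\ge o(L,L_1)+o(L,L_2)$, and likewise in the other argument. This proves (R1).

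Let $M$ be real and $L$ simple. Then $\mathbf r_{M,M}$ is a nonzero scalar. So the leading coefficient $\rho$ of $\mathbf R_{M,M\otimes L}$ is a nonzero multiple of $1\otimes\mathbf r_{M,L}$. Let $X\subsetneq M\otimes L$ be a submodule. By naturality, $\rho(M\otimes X)\subset X\otimes M$. Apply Lemma \ref{lem:sand} to $\mathbf r_{M,L}|_X$ and the projection onto $(M\otimes L)/X$. It shows that $\mathbf r_{M,L}(X)=0$.

Hence $M\otimes L$ has a simple head $H$, and $\mathbf r_{M,L}$ factors as $M\otimes L\xrightarrow{\pi}H\xrightarrow{\iota}L\otimes M$. The map $\rho$ vanishes on $M\otimes\ker\pi$. So every composition factor $S$ of $\ker\pi$ has $\Lambda(M,S)<\Lambda(M,L)$. On $M\otimes H$, the map $\rho$ induces a multiple of $(\pi\otimes1)(1\otimes\iota)$, which is nonzero by Lemma \ref{lem:sand}. So $\Lambda(M,H)=\Lambda(M,L)$, and $H=M\nabla L$ occurs exactly once.

The adjoint of $\mathbf r_{M,H}$ is therefore a composite of nonzero $U$-linear maps $H\otimes M^*\to L\to{}^*M\otimes H$. Its image is $L$. Thus $H$ determines $L$ over $U$, and by (F3) it determines $L$ up to a Laurent monomial in the $f_c$. Tensoring $L$ with $f_c$ tensors $H$ with $f_c$. So $H$ determines $L$.

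The mirror argument treats $L\nabla M$, which is the image of $\mathbf r_{L,M}$ and hence a submodule of $M\otimes L$. If it is isomorphic to $H$, it cannot lie in $\ker\pi$. Then $M\otimes L$ is simple. This proves (R2).

Finally, $\mathbf r_{f_c,L}$ and $\mathbf r_{L,f_c}$ are isomorphisms for every simple $L$. So $\Lambda$ is additive with respect to factors $f_c$ in either argument, and it extends to their inverses. By \eqref{add}, this extension preserves (R1) and (R2).
\end{proof}

\begin{thebibliography}{99}
\bibitem{ALL} X.-J. An, J.-R. Li and Y.-F. Luo, \emph{Monoidal categorification of generalized cluster algebras and conjectures of Fraser and Gleitz}, arXiv:2606.16361.
\bibitem{CP} V. Chari and A. Pressley, \emph{Quantum affine algebras at roots of unity}, Represent. Theory \textbf{1} (1997), 280--328.
\bibitem{CS} L. Chekhov and M. Shapiro, \emph{Teichm\"uller spaces of Riemann surfaces with orbifold points of arbitrary order and cluster variables}, Int. Math. Res. Not. (2014), 2746--2772.
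\bibitem{DWZ} H. Derksen, J. Weyman and A. Zelevinsky, \emph{Quivers with potentials and their representations II: Applications to cluster algebras}, J. Amer. Math. Soc. \textbf{23} (2010), 749--790.
\bibitem{Fr} C. Fraser, \emph{Cyclic symmetry loci in Grassmannians}, arXiv:2010.05972.
\bibitem{FM01} E. Frenkel and E. Mukhin, \emph{Combinatorics of $q$-characters of finite-dimensional representations of quantum affine algebras}, Comm. Math. Phys. \textbf{216} (2001), 23--57.
\bibitem{FM02} E. Frenkel and E. Mukhin, \emph{The $q$-characters at roots of unity}, Adv. Math. \textbf{171} (2002), 139--167.
\bibitem{FMgl} E. Frenkel and E. Mukhin, \emph{The Hopf algebra $\mathrm{Rep}\,U_q\widehat{\mathfrak{gl}}_\infty$}, Selecta Math. \textbf{8} (2002), 537--635.
\bibitem{Fu} Q. Fu, \emph{Affine quantum Schur algebras at roots of unity}, arXiv:1205.2997.
\bibitem{GLS} C. Geiss, B. Leclerc and J. Schr\"oer, \emph{Factorial cluster algebras}, Doc. Math. \textbf{18} (2013), 249--274.
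\bibitem{GSV} M. Gekhtman, M. Shapiro and A. Vainshtein, \emph{Periodic staircase matrices and generalized cluster structures}, arXiv:1912.00453.
\bibitem{Gl} A.-S. Gleitz, \emph{Quantum affine algebras at roots of unity and generalised cluster algebras}, arXiv:1410.2446.
\bibitem{HL} D. Hernandez and B. Leclerc, \emph{Cluster algebras and quantum affine algebras}, Duke Math. J. \textbf{154} (2010), 265--341.
\bibitem{In} R. Inoue, \emph{Cluster realization of Weyl groups and $q$-characters of quantum affine algebras}, Lett. Math. Phys. \textbf{111} (2021).
\bibitem{IY} R. Inoue and T. Yamazaki, \emph{Invariants of Weyl group action and $q$-characters of quantum affine algebras}, Algebr. Represent. Theory \textbf{26} (2023).
\bibitem{KKKO15} S.-J. Kang, M. Kashiwara, M. Kim and S.-j. Oh, \emph{Simplicity of heads and socles of tensor products}, Compos. Math. \textbf{151} (2015), 377--396.
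\bibitem{KKKO18} S.-J. Kang, M. Kashiwara, M. Kim and S.-j. Oh, \emph{Monoidal categorification of cluster algebras}, J. Amer. Math. Soc. \textbf{31} (2018), 349--426.
\bibitem{KK} M. Kashiwara and M. Kim, \emph{Laurent phenomenon and simple modules of quiver Hecke algebras}, Compos. Math. \textbf{155} (2019).
\bibitem{KKOP} M. Kashiwara, M. Kim, S.-j. Oh and E. Park, \emph{Monoidal categorification and quantum affine algebras}, Compos. Math. \textbf{156} (2020).
\bibitem{KKOP24} M. Kashiwara, M. Kim, S.-j. Oh and E. Park, \emph{Laurent family of simple modules over quiver Hecke algebras}, Compos. Math. \textbf{160} (2024).
\bibitem{LV} A. Lauda and M. Vazirani, \emph{Crystals from categorified quantum groups}, Adv. Math. \textbf{228} (2011), 803--861.
\bibitem{Lin} X. Lin, \emph{$H$-based quivers with potentials and their representations}, arXiv preprint, September 2025.
\bibitem{NR} T. Nakanishi and D. Rupel, \emph{Companion cluster algebras to a generalized cluster algebra}, arXiv:1504.06758.
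\bibitem{Qin} F. Qin, \emph{Triangular bases in quantum cluster algebras and monoidal categorification conjectures}, Duke Math. J. \textbf{166} (2017), 2337--2442.
\bibitem{Sa} H. Sakamoto, \emph{Monoidal analog of cluster-tilting theory and monoidal reachability of acyclic cluster algebras}, arXiv:2611.34918.
\end{thebibliography}
\end{document}
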